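\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\dd}{\mathrm d}
\newcommand{\NN}{\mathcal N}
\newcommand{\USp}{\mathrm{USp}}
\newcommand{\spc}{\mathrm{sp}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Real moments of quadratic $L$-functions and their derivatives]{Real Moments of Quadratic $L$-functions and their Derivatives:\\ From the $2j-k$ Determinant to the Hyperelliptic Family}
\author{Claude}
\date{Autonomous unpublished manuscript}

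\begin{abstract}
Averages over $\USp(2g)$, expressed through the Barnes function, $2j-k$ determinants and Painlev\'e III$'$, are expected to give the moments of quadratic $L$-functions and of their derivatives. We prove these predictions for all real non-negative exponents for the quadratic $L$-functions of genus $g$ over $\F_q(t)$, whenever $q$ and $g$ both tend to infinity, however slowly $q$ grows. In particular, for a fixed large $q$ the Keating--Snaith formula for a non-integer moment holds as $g\to\infty$ up to a factor arbitrarily close to $1$. Further Fisher--Hartwig factors may be inserted, uniformly in their positions. The proof combines recent vanishing theorems for the homology of braid groups with Bernstein--Szeg\H{o} polynomials and Harper's method.
\end{abstract}

\maketitle

\begin{itemize}
\item[] \footnotesize \textit{2020 Mathematics Subject Classification.} 11M50, 11M38, 60B20, 42C05, 47B35.
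\item[] \footnotesize \textit{Keywords.} moments of $L$-functions, function fields, random matrix theory, $2j-k$ determinants, Bernstein--Szeg\H{o} polynomials, Painlev\'e equations
\end{itemize}

\tableofcontents

\section{Motivation}

A Haar distributed matrix $\Theta\in\USp(2g)$ has eigenvalues $e^{\pm i\vartheta_1},\dots,e^{\pm i\vartheta_g}$, whose angles have a joint density proportional to
\begin{equation}\label{weyl}
\prod_{1\le j<k\le g}(\cos\vartheta_j-\cos\vartheta_k)^2\prod_{j=1}^g\sin^2\vartheta_j,\qquad \vartheta_j\in[0,\pi].
\end{equation}
Write $\E_H$ for this average and $\Lambda(z)=\det(1-z\Theta)$. Keating and Snaith \cite{KS} showed that for real $s\ge0$, as $g\to\infty$,
\begin{equation}\label{KS}
\E_H\,\Lambda(1)^s\sim c(s)\,g^{s(s+1)/2},\qquad
c(s)=2^{s^2/2}\,\frac{G(1+s)\sqrt{\Gamma(1+s)}}{\sqrt{G(1+2s)\Gamma(1+2s)}},
\end{equation}
where $G$ is the Barnes function. They conjectured that the same constant, multiplied by an Euler product, governs the moments of quadratic $L$-functions at the central point.

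For derivatives the constants are less explicit. Altu\u{g}, Bettin, Petrow, Rishikesh and Whitehead \cite{ABP} expressed the integer moments of $\Lambda''(1)$ through
\begin{equation}\label{tau}
\mathcal T_{n,\ell}(u)=\det\big(\gamma_{2j-k+\ell}(u)\big)_{0\le j,k\le n-1},\qquad
\gamma_l(u)=\frac1{2\pi i}\oint\frac{e^{\zeta+u\zeta^{-2}}}{\zeta^{l+1}}\,\dd\zeta .
\end{equation}
This application led Gharakhloo and Witte \cite{GW} to develop the theory of $2j-k$ determinants and their bi-orthogonal polynomials, which they have since characterised by Riemann--Hilbert problems \cite{GW2}. The random matrix side of the problem is now well understood. Andrade and Best \cite{AB} treated derivatives of higher order. Assiotis, Gunes, Keating and Wei \cite{AGKW} found the limits of all joint moments with real exponents and, building on \cite{Gu}, gave the Painlev\'e description asked for in \cite{ABP,GW}; see also \cite{ABKSW}.

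Our subject is the question behind this programme: do these constants describe actual $L$-functions? We consider the quadratic characters $\chi_D$ of $\F_q[t]$ with $\deg D=2g+1$, for which the conjectures of \cite{CFKRS} were formulated by Andrade and Keating \cite{AK}. Three kinds of result are available.
\begin{itemize}
\item If $q\to\infty$ with $g$ fixed, every continuous statistic tends to its Haar average, by the theorems of Deligne and Katz--Sarnak \cite{KaS}. The conjectures concern the opposite order of limits.
\item For fixed $q$, low integer moments were evaluated analytically; see Florea \cite{Fl}. Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW} obtained every integer moment when $q$ is large in terms of the exponent. Wang \cite{Wa} extended their method to ratios and applied it to low-lying zeros.
\item For non-integer exponents the methods of Soundararajan \cite{So}, Harper \cite{Ha} and Radziwi\l\l--Soundararajan \cite{RS1} give bounds, but not the constant; see \cite{Fl} for function fields.
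\end{itemize}
We know of no earlier determination of the constant in a non-integer moment outside the regime of Deligne's theorem. The obstacle is that $L(\frac12,\chi_D)^s$ is not a polynomial in the Frobenius matrix, and that its mean is carried by a proportion of the family which decays like a power of $g$.

We prove that, for every real $s\ge0$,
\begin{equation}\label{intro}
\lim_{q\to\infty}\ \limsup_{g\to\infty}\ \left|\frac{\text{mean of }L(\frac12,\chi_D)^s}{c(s)\,g^{s(s+1)/2}}-1\right|=0 .
\end{equation}
The same holds for all joint moments of derivatives with real exponents, with the constants of \cite{AGKW}. Both statements are cases of Theorem \ref{main}. The conjectural Euler product is $1+O(1/q)$, which is why it does not appear in \eqref{intro}. We do not prove the exact asymptotics at a fixed $q$.

The proof uses several existing ideas. We factor the $L$-function into a short Euler product and a product over nearby zeros, in the spirit of \cite{GHK,BF}. We replace the real power of the Euler product by a polynomial, following \cite{Ha,RS1}. Weighting zero statistics by polynomials in the primes is an idea of \cite{RS2}, and separating small from large representations goes back to Sawin \cite{Sa}. The new step is Proposition \ref{transfer}, which evaluates all correlations of the zeros under the polynomial weight, with an error that is small compared with the mean of that weight.

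\subsection{Outline}
The notation and the main theorem are in \S\ref{s2}. In \S\ref{s3} we compare polynomials of low degree with two probabilistic models. In \S\ref{s4} we state the topological input, which controls characters of high degree. In \S\ref{s5} we construct the polynomial weight, and in \S\ref{s6} we compute zero statistics under it. The proof is completed in \S\ref{s7}. In \S\ref{s8} we return to \eqref{tau} and to Painlev\'e III$'$, and \S\ref{s9} lists open problems.

\section{Definitions and Notations}\label{s2}

Let $q$ be an odd prime power. We write $\E_q$ for the uniform average over the $q^{2g+1}(1-1/q)$ monic squarefree $D\in\F_q[t]$ of degree $2g+1$. For monic $f$ put $|f|=q^{\deg f}$ and $\chi_D(f)=(D/f)$. The letter $P$ denotes monic primes. By Weil's theorem there is a conjugacy class $\Theta_D$ in $\USp(2g)$ with
\[
L(\tfrac12+\alpha,\chi_D)=\sum_f\chi_D(f)|f|^{-1/2-\alpha}=\det(1-q^{-\alpha}\Theta_D).
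\]
Thus both $\E_q$ and $\E_H$ act on class functions. The function
\begin{equation}\label{phi}
\varphi(x):=e^x\Lambda(e^{-x/g})=\prod_{i=1}^g\big(2\cosh(x/g)-2\cos\vartheta_i\big)
\end{equation}
is even and has non-negative Taylor coefficients. At $\Theta=\Theta_D$,
\begin{equation}\label{deriv}
\frac{L^{(k)}(\frac12,\chi_D)}{(g\log q)^k}=(-1)^k\sum_{0\le 2i\le k}\binom{k}{2i}\varphi^{(2i)}(0).
\end{equation}

Let $\eta_j=1$ for even $j$ and $\eta_j=0$ for odd $j$. For a finitely supported complex sequence $u=(u_j)_{j\ge1}$ put
\[
Z(u):=\exp\sum_{j\ge1}\frac{u_j^2/2+\eta_ju_j}{j}.
\]

\begin{definition}
Fix integers $M,p\ge0$ and real numbers $s_0\ge0$, $s_1,\dots,s_p>0$. Fix a continuous $\Psi:[0,\infty)^{M+1}\to\C$ with $\Psi(tx)=t^{s_0}\Psi(x)$ for $t>0$. For $\theta_0=0$ and $\theta_1,\dots,\theta_p\in\R$ define
\begin{equation}\label{F}
F:=\Psi\big(\varphi(0),\varphi''(0),\dots,\varphi^{(2M)}(0)\big)\prod_{l=1}^p|\Lambda(e^{i\theta_l})|^{s_l},
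\end{equation}
\begin{equation}\label{N}
\alpha_j:=\sum_{l=0}^ps_l\cos j\theta_l,\qquad \NN:=Z(\alpha_1,\dots,\alpha_g,0,0,\dots),\qquad \sigma:=\sum_{l=0}^ps_l .
\end{equation}
\end{definition}

We always have $\NN\gg g^{-\sigma}$. For $p=0$ we have $\NN\asymp g^{s_0(s_0+1)/2}$.

\begin{theorem}\label{main}
For every $\delta>0$ there is $n_0$, depending only on $\delta$, $\Psi$ and $s_0,\dots,s_p$, such that
\[
|\E_qF-\E_HF|\le\delta\,\NN
\]
for all odd prime powers $q\ge n_0$, all $g\ge n_0$ and all $\theta_1,\dots,\theta_p$.
\end{theorem}

From now on, limits and $o(\cdot)$ refer to $\min(q,g)\to\infty$ and are uniform in the angles. Constants $C$ may depend on $\Psi$ and the exponents, but never on $q$, $g$ or the angles.

\begin{definition}
Put $Y_j:=-\operatorname{tr}\Theta^j$ and $u\cdot Y:=\sum_ju_jY_j/j$. We regard the $Y_j$ also as indeterminates, with $\deg Y_j=j$. For a polynomial $Q$ in them, $\|Q\|_1$ is the sum of the moduli of its coefficients.
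\end{definition}

We have $\log\Lambda(z)=\sum_jY_jz^j/j$ for $|z|<1$. The Euler product gives
\begin{equation}\label{explicit}
Y_j(\Theta_D)=q^{-j/2}\sum_{\deg P\mid j}\deg P\;\chi_D(P)^{j/\deg P}.
\end{equation}

\begin{definition}
In the \emph{Gaussian model} $\E_G$, the $Y_j$ are independent normal variables with mean $\eta_j$ and variance $j$, so that $\E_Ge^{u\cdot Y}=Z(u)$. In the \emph{Euler model} $\E_X$, they are given by \eqref{explicit} with $\chi_D(P)$ replaced by independent symmetric variables $X(P)\in\{0,\pm1\}$, where $X(P)=0$ with probability $1/(|P|+1)$.
\end{definition}

\section{Polynomials of low degree}\label{s3}

On polynomials of degree at most $g$, each of our two averages is described by its model. The results of this section are standard, and we include proofs to make the uniformity in $q$ visible.

\begin{lemma}\label{short}
If $\deg Q\le g$, then $\E_HQ=\E_GQ$ and $|\E_qQ-\E_XQ|\le C(9/q)^{g/2}\|Q\|_1$.
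\end{lemma}

\begin{proof}
The first statement is the theorem of Diaconis and Shahshahani; see \cite{DS,HR}. For the second, let $f$ be monic and $\chi=(\cdot/f)$. Summing over monic squarefree $D$,
\[
\sum_D\chi(D)z^{\deg D}=\mathcal L(z,\chi)\,(1-qz^2)\prod_{P\mid f}(1-z^{2\deg P})^{-1},
\]
where $\mathcal L(z,\chi)=\sum_{h\text{ monic}}\chi(h)z^{\deg h}$. If $f$ is not a square, $\mathcal L$ is a polynomial of degree less than $\deg f$ whose inverse roots have modulus at most $\sqrt q$. If $f$ is a square, $\mathcal L=(1-qz)^{-1}\prod_{P\mid f}(1-z^{\deg P})$. In both cases the generating function is $O(3^{\deg f})$ on $|z|=q^{-1/2}$.

Extract the coefficient of $z^{2g+1}$ on this circle. In the square case we cross the pole $z=1/q$, which contributes $\prod_{P\mid f}(1+1/|P|)^{-1}$ to the average. Extending $X$ multiplicatively, we get
\[
\E_q\chi_D(f)=\E_XX(f)+O(3^{\deg f}q^{-g}).
\]
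By \eqref{explicit}, a monomial of degree $n\le g$ is a combination of values $\chi_D(f)$ with $\deg f=n$. The coefficients are positive with sum $q^{n/2}$, and the claim follows.
\end{proof}

The two models are close to each other on exponentials, with a \emph{relative} error.

\begin{lemma}\label{models}
Let $u$ be finitely supported, with $|u_j|\le K$ and $K\ge1$.
\begin{itemize}
\item[(i)] If $q\ge q_0(K)$, then $\E_Xe^{u\cdot Y}=Z(u)\big(1+O_K(1/q)\big)$.
\item[(ii)] If $u$ is real, then $\E_Xe^{u\cdot Y}\le e^{CK^2}Z(u)$ for all $q$, with $C$ absolute.
\end{itemize}
\end{lemma}

\begin{proof}
We have $u\cdot Y=\sum_P\big(x_PX(P)+y_PX(P)^2\big)$, where for $d=\deg P$
\[
x_P=u_d|P|^{-1/2}+O(K|P|^{-3/2}),\qquad y_P=\tfrac12u_{2d}|P|^{-1}+O(K|P|^{-2}).
\]
There are $q$ primes of degree $1$ and $q^d/d+O(q^{d/2})$ of degree $d\ge2$. Hence
\[
\sum_P(x_P^2/2+y_P)=\log Z(u)+O(K^2/q).
\]
With $\epsilon_P=1/(|P|+1)$, the factor of $\E_Xe^{u\cdot Y}$ at $P$ is $\epsilon_P+(1-\epsilon_P)e^{y_P}\cosh x_P$. For large $q$ its logarithm is $x_P^2/2+y_P+O_K(|P|^{-2})$, which gives (i). For real $u$, the bound $\cosh x\le e^{x^2/2}$ and Hoeffding's lemma show that the logarithm is at most $x_P^2/2+y_P+\epsilon_P|y_P|+y_P^2/8$. This gives (ii).
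\end{proof}

\section{Characters of high degree}\label{s4}

For a partition $\lambda$ with at most $g$ parts, let $V_\lambda$ be the irreducible representation of $\USp(2g)$ with highest weight $\lambda$, and let $\spc_\lambda$ be its character. The polynomials of degree at most $n$ in the $Y_j$ restrict to the span of the $\spc_\lambda$ with $|\lambda|\le n$. Put
\[
\Big\|\sum c_\lambda\spc_\lambda\Big\|_*:=\sum|c_\lambda|\dim V_\lambda .
\]
This norm is submultiplicative, by the decomposition of tensor products.

The braid group $B_{2g+1}$ acts on $V_\lambda$ through the monodromy of the curves $y^2=D(t)$. We use the following two theorems.
\begin{itemize}
\item \cite{MPPRW}: there are absolute constants $A_0,B_0>0$ such that, for every $\lambda$, the group $H_k(B_{2g+1};V_\lambda)$ equals the stable homology $H_k(B_\infty;V_\lambda)$ when $k\le A_0g-B_0$.
\item \cite{BDPW}: $H_k(B_\infty;V_\lambda)=0$ when $k<|\lambda|/4$.
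\end{itemize}
The passage to finite fields is also carried out in \cite{BDPW}. By the trace formula, the comparison theorem and Deligne's bound, $H_k$ contributes at most $2q^{-k/2}\dim H_k$ to $|\E_q\spc_\lambda|$. Fuks's cell decomposition gives $\sum_k\dim H_k\le4^g\dim V_\lambda$. We obtain the following estimate, which is all that we need from topology.

\begin{theorem}[\cite{BDPW,MPPRW}]\label{top}
There are absolute constants $c_0>0$ and $g_0$ such that, for $g\ge g_0$ and $|\lambda|\ge g/8$,
\[
|\E_q\spc_\lambda|\le2\cdot4^g\,q^{-c_0g}\dim V_\lambda .
\]
\end{theorem}

Theorem \ref{top} is useful for functions whose norm $\|\cdot\|_*$ is at most $C^g$. To check this condition we use
\begin{equation}\label{Ynorm}
\|Y_j\|_*\le j\binom{4g+j}{j}.
\end{equation}
Indeed, Newton's identity reads $\operatorname{tr}\Theta^j=\sum_{k=1}^j(-1)^{k-1}k\,\operatorname{tr}(\wedge^k\Theta)\operatorname{tr}(\operatorname{Sym}^{j-k}\Theta)$. So $\|Y_j\|_*$ is at most $j$ times the coefficient of $z^j$ in $(1+z)^{2g}(1-z)^{-2g}$.

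\section{Truncated Euler products}\label{s5}

We first study a version of $F$ moved slightly off the critical line,
\[
F_*:=\prod_{l=0}^p|\Lambda(e^{i\theta_l-1/g})|^{s_l}=\exp\sum_{j\ge1}\frac{A_jY_j}{j},\qquad A_j:=e^{-j/g}\alpha_j .
\]
For an even function $w$ on the circle put $T_w:=\sum_{i=1}^gw(\vartheta_i)$. The Poisson kernel satisfies
\begin{equation}\label{poisson}
\mathcal P_y(\theta):=\frac{\sinh y}{\cosh y-\cos\theta}=1+2\sum_{j\ge1}e^{-jy}\cos j\theta,\qquad |\mathcal P_y'|\le\mathcal P_y/y .
\end{equation}
The next lemma is a hybrid Euler--Hadamard product in which the factor over zeros is bounded.

\begin{lemma}\label{hybrid}
Let $N\ge1$ be an integer and $a^N_j:=A_j(1-j/N)_+^2$. There is an even function $v_N\ge0$, with mean value $2\sigma/N$ and $|v_N'|\le gv_N$, such that
\[
F_*=\exp\big(a^N\cdot Y+2\sigma g/N-T_{v_N}\big).
\]
\end{lemma}

\begin{proof}
Let $h_j=(2N-j)/N^2$ for $0\le j\le N$ and $h_j=1/j$ for $j\ge N$. Then $1/j=h_j+(1-j/N)_+^2/j$ for $j\ge1$. The sequence $h_j$ is convex and decreases to zero, so $h_0+2\sum h_j\cos j\theta$ is the Fourier series of a non-negative function. Therefore
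\[
v_N(\theta):=\sigma h_0+2\sum_{j\ge1}h_jA_j\cos j\theta
\]
is a positive superposition of translates of $\mathcal P_{1/g}$, and \eqref{poisson} gives the bound on $v_N'$. Finally $T_{v_N}=2\sigma g/N-\sum_jh_jA_jY_j$.
\end{proof}

\subsection{The polynomial weight}
Fix a small $\varepsilon>0$. Constants in this section do not depend on $\varepsilon$. Let $R$ be the largest integer with $2^R\le\varepsilon g$, and define
\[
I_b:=\{j:2^b\le j<2^{b+1}\},\qquad x_b:=g/2^b,\qquad \ell_b:=2\lceil x_b^{3/4}\rceil .
\]
Thus $1/\varepsilon\le x_R<2/\varepsilon$ and $\sum_{j\in I_b}1/j\le1$. Let $\exp_\ell(y)=\sum_{n\le\ell}y^n/n!$, which is positive on $\R$ when $\ell$ is even.

\begin{definition}
For $0\le b<r\le R$ put $S_{b,r}:=\sum_{j\in I_b}a_j^{2^r}Y_j/j$, and
\[
W_r:=\prod_{b<r}\exp_{\ell_b}(S_{b,r})>0,\qquad W_0:=1,\qquad W:=W_R .
\]
\end{definition}

\begin{lemma}\label{Wsize}
If $\varepsilon$ is small enough, then $\deg W_r\le g/8$, $\|W_r\|_1\le Cg^\sigma$ and $\|W\|_*\le C^g$.
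\end{lemma}

\begin{proof}
The degree is at most $\sum_{b<R}2^{b+1}\ell_b\le8g\sum_{b<R}x_b^{-1/4}\le C\varepsilon^{1/4}g$. Next, $\|W_r\|_1\le\exp\sum_{j\le g}\sigma/j$. Finally \eqref{Ynorm} gives $\|S_{b,R}\|_*\le(Cx_b)^{2^{b+1}}$, so
\[
\log\|W\|_*\le R+8g\sum_{b<R}x_b^{-1/4}\log(Cx_b)\le Cg.\qedhere
\]
\end{proof}

Although $W_r$ is a polynomial, it is also a mixture of exponentials. This is what allows us to apply Lemma \ref{models}.

\begin{lemma}\label{mixture}
There is a complex measure $\mu_r$ with $W_r=\int e^{a\cdot Y}\dd\mu_r(a)$. It is carried by the sequences with $a_j=t_ba_j^{2^r}$ on $I_b$, where $t_b=1$ or $|t_b|=2$. If $\nu(a)$ is the number of $b$ with $t_b\ne1$, then for every $K$
\begin{equation}\label{mix}
\int e^{K\nu}\,\dd|\mu_r|\le C_K,\qquad |Z(a)|+Z(\operatorname{Re}a)\le\NN\,e^{C(\nu(a)+x_r)} .
\end{equation}
\end{lemma}

\begin{proof}
Multiply together the identities
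\[
\exp_\ell(y)=e^y-\frac1{2\pi i}\oint_{|t|=2}\frac{e^{ty}\,\dd t}{t^{\ell+1}(t-1)} .
\]
The measure in the contour integral has total variation at most $2^{-\ell}$. So the integral in \eqref{mix} is at most $\prod_b(1+e^K2^{-\ell_b})\le C_K$.

For $j\le2^r$ we have $a_j^{2^r}=\alpha_j+O(j/2^r)$. Hence $\log Z(a^{2^r})=\log\NN+O(1+\log x_r)$. Altering a bounded sequence by $O(1)$ on one block changes $\log Z$ by $O(1)$. This proves the second bound.
\end{proof}

\subsection{Approximation in the mean}
With $N=2^R$ put
\begin{equation}\label{U}
U:=F_*\,W\,e^{-a^N\cdot Y}=e^{2\sigma x_R}\,W\,e^{-T_{v_N}} .
\end{equation}
The proof of the next result follows Harper's argument \cite{Ha}.

\begin{proposition}\label{harper}
Let $\E$ be $\E_q$ or $\E_H$. Then
\[
\limsup\NN^{-1}\E F_*\le C,\qquad \limsup\NN^{-1}\E|F_*-U|\le\delta(\varepsilon),
\]
where $\delta(\varepsilon)\to0$ as $\varepsilon\to0$.
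\end{proposition}

\begin{proof}
For $b<R$ and $i=0,1,2$ put $V_{b,i}=\sum_{j\in I_b}A_j(j/2^b)^iY_j/j$. Call the block $b$ \emph{bad} if $|V_{b,i}|>\ell_b/30$ for some $i$. We have
\[
S_{b,r}=V_{b,0}-2^{1+b-r}V_{b,1}+4^{b-r}V_{b,2}.
\]
So if $b$ is not bad, then $|S_{b,r}|\le\ell_b/10$ for all $r>b$. Taylor's formula then gives $|e^{-S_{b,r}}\exp_{\ell_b}(S_{b,r})-1|\le e^{-\ell_b}$. Put $\delta_1=\sum_{b<R}e^{-\ell_b}$, which tends to zero with $\varepsilon$, uniformly in $g$.

If no block is bad, Lemma \ref{hybrid} gives
\begin{equation}\label{good}
|F_*-U|\le C\delta_1F_*,\qquad F_*\le2e^{2\sigma x_R}W .
\end{equation}
Otherwise let $b$ be the first bad block and put $k=\lfloor x_b/8\rfloor$. Lemma \ref{hybrid} with $N=2^b$, together with \eqref{U}, gives
\begin{equation}\label{bad}
F_*+U\le e^{2\sigma x_b}\,(2W_b+W_R)\sum_{i=0}^2\Big(\frac{30V_{b,i}}{\ell_b}\Big)^{2k}.
\end{equation}
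The right side is a non-negative polynomial of degree at most $g/8+g/2$, and its norm $\|\cdot\|_1$ is at most $C^g$. By Lemma \ref{short} we may compute its mean in the relevant model. The total error, summed over $b$, is $o(\NN)$.

For $r\in\{b,R\}$ we use
\[
W_r\le\int e^{\operatorname{Re}a\cdot Y}\dd|\mu_r|,\qquad V^{2k}\le(4k)^k\big(e^{\sqrt kV}+e^{-\sqrt kV}\big).
\]
The resulting exponents differ from $\operatorname{Re}a$ by $O(\sqrt k)$ on the block $I_b$, which changes $\log Z$ by $O(k)$. By Lemma \ref{models}(ii) and \eqref{mix}, the mean of $W_rV_{b,i}^{2k}$ in either model is at most $(Ck)^ke^{Cx_b}\NN$.

Since $\ell_b^2\ge x_b^{3/2}$ and $x_b/16\le k\le x_b$, the model mean of the right side of \eqref{bad} is at most
\[
\NN\exp\big(Cx_b-\tfrac1{32}x_b\log x_b\big).
\]
The sum over $b<R$ is at most $\delta_2\NN$, where $\delta_2\to0$ with $\varepsilon$.

In the same way $\E W\le Ce^{Cx_R}\NN+o(\NN)$. Taking one fixed value of $\varepsilon$ in \eqref{good} and \eqref{bad} proves the first assertion. The second then follows with $\delta(\varepsilon)=C\delta_1+\delta_2$.
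\end{proof}

\section{Zero statistics under the polynomial weight}\label{s6}

In this section $\varepsilon$ is fixed and constants may depend on it.

\begin{definition}
Let $\mathcal W_B$ be the set of real even trigonometric polynomials $w$ of degree at most $Bg$ with $\int_{-\pi}^\pi|w|\le B/g$.
\end{definition}

If $w=\hat w_0+2\sum\hat w_j\cos j\theta$ lies in $\mathcal W_B$, then $|\hat w_j|\le B/g$ and
\begin{equation}\label{Tw}
T_w=g\hat w_0-\sum_{1\le j\le Bg}\hat w_jY_j .
\end{equation}
In particular $w=O_B(1)$, and $\|T_w\|_*\le C_B^g$ by \eqref{Ynorm}. The degree of $T_w^m$ may be any multiple of $g$, so Lemma \ref{short} does not apply to it.

\subsection{The components of low degree}
For a finitely supported sequence $y$ put $y^\tau=(\tau^jy_j)_j$, and expand
\[
\mathcal E_{y^\tau}:=\frac{e^{y^\tau\cdot Y}}{Z(y^\tau)}=\sum_{n\ge0}\tau^n\mathcal E_{y,n}.
\]
As $y$ varies, the polynomials $\mathcal E_{y,n}$ span a space $\mathcal H_n$. By triangularity, $\mathcal H_0+\dots+\mathcal H_n$ is the space of all polynomials of degree at most $n$. We have
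\begin{equation}\label{wick}
\E_G\big[\mathcal E_{y^\tau}\mathcal E_{c^{\tau'}}\big]=\exp\sum_j(\tau\tau')^jy_jc_j/j,
\end{equation}
so the $\mathcal H_n$ are mutually orthogonal. By Lemma \ref{short}, for $n\le g/2$ the space $\mathcal H_n$ restricts isometrically onto the span of the $\spc_\lambda$ with $|\lambda|=n$.

We now show that the low components of $T_w^m$ are also mixtures of exponentials.

\begin{lemma}\label{BS}
Let $m\ge0$, $w\in\mathcal W_B$ and $Q=T_w^m$. There is a complex measure $\mathfrak m$ of total variation at most $C$, carried by sequences $c=(c_1,\dots,c_g)$ with
\begin{equation}\label{cj}
|c_j|\le C,\qquad |\operatorname{Re}c_j|\le Cj/g,
\end{equation}
such that for $n\le g/2$ the component of $Q$ in the span of the $\spc_\lambda$ with $|\lambda|=n$ is
\[
Q_n=\int\mathcal E_{c,n}\,\dd\mathfrak m(c).
\]
Here $C$ depends only on $B$ and $m$.
\end{lemma}

\begin{proof}
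By \eqref{wick} it suffices to find $\mathfrak m$ such that, for every real $y$, as $\tau\to0$,
\begin{equation}\label{target}
\E_H\big[Q\,\mathcal E_{y^\tau}\big]=\int\exp\Big(\sum_j\tau^jy_jc_j/j\Big)\dd\mathfrak m(c)+O(\tau^{g+1}).
\end{equation}
For $m=0$ we take the unit mass at $c=0$. For $m\ge1$, $Q$ is a sum of boundedly many terms
\[
Q'=\sum_{i_1,\dots,i_k\text{ distinct}}w_1(\vartheta_{i_1})\cdots w_k(\vartheta_{i_k}),\qquad k\le m,
\]
where the $w_l$ are powers of $w$. They lie in $\mathcal W_{B'}$ with $B'=B'(B,m)$. It is enough to treat one such $Q'$.

\emph{The kernel.} For small real $\tau$ we have $e^{y^\tau\cdot Y}=\prod_i|h(e^{i\vartheta_i})|^{-2}$, where $h(z)=\exp\sum_j\tau^jy_jz^j/j$. Replace $h$ by its Taylor polynomial $\tilde h$ of degree $g$. This has no zeros in $|z|\le2$, where it differs from $h$ by $O(\tau^{g+1})$.

Multiplying \eqref{weyl} by $\prod_i|\tilde h(e^{i\vartheta_i})|^{-2}$ gives an orthogonal polynomial ensemble with a Bernstein--Szeg\H{o} weight. By \cite[Theorem 2.6]{Sz}, its orthonormal functions of degrees $n=g-1$ and $n=g$ are
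\[
\sqrt{2/\pi}\,\sin\big((n+1)\theta-\arg\tilde h(e^{i\theta})\big),
\]
and the ratio of the leading coefficients of the two polynomials is $1/2$. By the Christoffel--Darboux formula, the correlation kernel is, up to $O(\tau^{g+1})$,
\[
K(\theta,\theta')=\frac1{2\pi}\left[\frac{\sin(\psi(\theta)-\psi(\theta'))}{\sin\frac12(\theta-\theta')}-\frac{\sin(\psi(\theta)+\psi(\theta'))}{\sin\frac12(\theta+\theta')}\right],
\]
where
\[
\psi(\theta)=(g+\tfrac12)\theta-\sum_j\tau^jy_j\frac{\sin j\theta}{j}.
\]
Lemma \ref{short} gives $\E_He^{y^\tau\cdot Y}=Z(y^\tau)+O(\tau^{g+1})$. Hence
\[
\E_H\big[Q'\mathcal E_{y^\tau}\big]=2^{-k}\int_{[-\pi,\pi]^k}\prod_{l=1}^kw_l(\phi_l)\,\det\big(K(\phi_l,\phi_{l'})\big)_{l,l'}\,\dd\phi+O(\tau^{g+1}).
\]

\emph{Removing the denominators.} The integrand is entire and $2\pi$-periodic in each variable. Move $\phi_l$ to the segment $[-\pi,\pi]+il/g$. This multiplies the $L^1$ norm of $w_l$ by at most $e^{B'k}$.

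Every denominator now has modulus at least $1/(2g)$, except in the first term of a diagonal entry. That term is entire in $\theta'$, so we replace it by its mean over the circle $|\theta'-\phi_l|=1/g$. There the denominator has modulus at least $1/(3g)$.

Expand the determinant and the sines in the numerators. The integral becomes a superposition, of total variation $O(g^k\prod_l\|w_l\|_{L^1})=O(1)$, of expressions
\[
\exp\Big(i\sum_{e=1}^{2k}\pm\psi(\phi'_e)\Big),\qquad |\operatorname{Im}\phi'_e|\le(k+1)/g .
\]
Each of these is a bounded factor independent of $y$ and $\tau$, multiplied by $\exp\sum_j\tau^jy_jc_j/j$ with $c_j=\sum_e\mp i\sin j\phi'_e$. These $c_j$ satisfy \eqref{cj} for $j\le g$. The terms with $j>g$ contribute $O(\tau^{g+1})$. This proves \eqref{target}.
\end{proof}

\subsection{Comparison of the two averages}

\begin{proposition}\label{transfer}
For fixed $B$ and $m\ge0$, uniformly in $w\in\mathcal W_B$,
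\[
\E_q\big[WT_w^m\big]-\E_H\big[WT_w^m\big]=o(\NN).
\]
\end{proposition}

\begin{proof}
Fix a smooth compactly supported $\omega:\R\to[0,1]$ which equals $1$ on $[0,\frac14]$ and vanishes on $[\frac12,\infty)$. Write $\omega(x)=\int\hat\omega(\xi)e^{i\xi x}\dd\xi$, with $\hat\omega$ rapidly decreasing. Put $Q=T_w^m$ and
\[
Q^\flat:=\sum_{n\ge0}\omega(n/g)\,Q_n .
\]

\emph{High degrees.} The difference $Q-Q^\flat$ contains only characters with $|\lambda|>g/4$, and $\|Q-Q^\flat\|_*\le\|Q\|_*\le C^g$. Since $\deg W\le g/8$, we have $\E_H[W\spc_\lambda\spc_{\lambda'}]=0$ when $|\lambda|>|\lambda'|+g/8$. So $W(Q-Q^\flat)$ contains only characters with $|\lambda'|>g/8$, and its Haar mean is zero. By Lemma \ref{Wsize} and Theorem \ref{top},
\[
|\E_q[W(Q-Q^\flat)]|\le C^gq^{-c_0g}=o(\NN).
\]

\emph{Low degrees.} By Lemma \ref{BS}, $Q^\flat$ is a polynomial of degree at most $g/2$. Moreover
\[
\sum_n\|\mathcal E_{c,n}\|_1\le\exp\sum_{j\le g}C/j,
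\]
so $\|Q^\flat\|_1\le Cg^C$. Lemma \ref{short} now gives
\[
\E_H[WQ^\flat]=\E_G[WQ^\flat],\qquad \E_q[WQ^\flat]=\E_X[WQ^\flat]+o(\NN).
\]

\emph{The two models.} With $\tau=e^{i\xi/g}$, Lemmas \ref{mixture} and \ref{BS} give
\[
WQ^\flat=\iiint\hat\omega(\xi)\,\frac{e^{(a+c^\tau)\cdot Y}}{Z(c^\tau)}\,\dd\xi\,\dd\mathfrak m(c)\,\dd\mu_R(a).
\]
The sequences $a+c^\tau$ are uniformly bounded and supported on $j\le g$, so we may take either model mean under the integrals. The Gaussian mean of the fraction is
\[
\mathcal G:=Z(a)\exp\sum_ja_j\tau^jc_j/j .
\]
By Lemma \ref{models}(i), its mean in the Euler model is $\mathcal G\,(1+O(1/q))$.

It remains to bound $|\mathcal G|$. The blocks with $t_b\ne1$ contribute $O(\nu(a))$ to the sum over $j$. On the other blocks $a_j$ is real, and \eqref{cj} gives
\[
|\operatorname{Re}(\tau^jc_j)|\le C\min\big(1,(1+|\xi|)j/g\big).
\]
Summing against $1/j$ over $j\le g$ and using \eqref{mix}, we get
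\[
|\mathcal G|\le C\NN\,e^{C\nu(a)}(2+|\xi|)^C .
\]
This is integrable against $|\hat\omega|\,\dd\xi\,\dd|\mathfrak m|\,\dd|\mu_R|$, with integral $O(\NN)$. Therefore $\E_X[WQ^\flat]-\E_G[WQ^\flat]=O(\NN/q)$.
\end{proof}

\subsection{Laplace functionals}
To pass from moments to exponentials we need a bound on the growth of the moments. For a continuous even $f$ on the circle put
\[
f^*(\theta):=\sup_{|t|\le1/g}|f(\theta+t)|,\qquad \|f\|_{\mathcal A}:=g\int_{-\pi}^\pi f^* .
\]

\begin{lemma}\label{growth}
Let $m\ge1$ and $g\ge4m$. There is $f^+\in\mathcal W_B$, with $B=1+Cm\|f\|_{\mathcal A}$, such that $f^+\ge|f|$ and
\[
\E_H\big[WT_{f^+}^m\big]\le C\NN\,\big(Cm\|f\|_{\mathcal A}\big)^m .
\]
Here $C$ does not depend on $m$ or $f$.
\end{lemma}

\begin{proof}
Let $n=\lfloor g/2m\rfloor$ and
\[
f^+(\theta)=g\int_{-\pi}^\pi f^*(\theta-t)\Big(\frac{\sin(nt/2)}{n\sin(t/2)}\Big)^2\dd t .
\]
The squared factor is at least $\frac12$ for $|t|\le1/g$, so $f^+\ge|f|$. The degree of $f^+$ is less than $n$, and its Fourier coefficients are at most $\|f\|_{\mathcal A}/n$ in modulus.

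As $\deg(WT_{f^+}^m)\le g$, we may compute in the Gaussian model. There
\[
\E_G[e^{a\cdot Y}Q(Y)]=Z(a)\,\E_G\,Q(Y+a)
\]
for every polynomial $Q$. By \eqref{Tw}, for $a$ in the support of $\mu_R$ the variable $T_{f^+}(Y+a)$ is a constant of size $O(m\|f\|_{\mathcal A})$ plus a centred normal variable of variance at most $\|f\|_{\mathcal A}^2$. Integrate over $a$ using \eqref{mix}.
\end{proof}

\begin{definition}
An even $C^1$ function $w\ge0$ on the circle is \emph{$K$-admissible} if $\int_{-\pi}^\pi w\le K/g$ and $|w'|\le Kgw$.
\end{definition}

\begin{proposition}\label{laplace}
For fixed $K$, uniformly over $K$-admissible $w$,
\[
\E_q\big[We^{-T_w}\big]-\E_H\big[We^{-T_w}\big]=o(\NN).
\]
\end{proposition}

\begin{proof}
Admissibility gives $w(\theta+t)\le e^{Kg|t|}w(\theta)$. Hence $\|w\|_{\mathcal A}\le C$ and $\|w(\cdot+t)-w\|_{\mathcal A}\le C\min(1,g|t|)$, the norm being given by the same formula for functions that are not even.

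Let $B\ge K+2$ be an integer and let $\tilde w$ be the Fej\'er mean of $w$ of order $Bg$. Then $\tilde w\ge0$, $\tilde w\in\mathcal W_B$, and
\[
\|\tilde w\|_{\mathcal A}\le C,\qquad \|w-\tilde w\|_{\mathcal A}\le CB^{-1}\log B .
\]
Put $f=w-\tilde w$, so that $|e^{-T_w}-e^{-T_{\tilde w}}|\le T_{f^+}$. Apply Lemma \ref{growth} and Proposition \ref{transfer} with $m=1$. For $\E=\E_H$ and for $\E=\E_q$ they give
\begin{equation}\label{fejer}
\limsup\NN^{-1}\,\E\big[W|e^{-T_w}-e^{-T_{\tilde w}}|\big]\le CB^{-1}\log B .
\end{equation}

Now fix $B$, and take any sequence of $q$, $g$, angles and $w$ with $\min(q,g)\to\infty$. Consider the two positive measures on $[0,\infty)$ given by the distribution of $T_{\tilde w}$ under $\NN^{-1}W\E_q$ and under $\NN^{-1}W\E_H$. By Proposition \ref{transfer}, the difference of their $m$-th moments tends to zero for each $m\ge0$. By Lemma \ref{growth}, these moments are eventually at most $C(Cm)^m$ for $m\ge1$, and the total masses are bounded by \eqref{mix}.

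Every subsequence therefore has a further subsequence along which both measures converge weakly, together with all their moments. The two limits have the same moments and a finite exponential moment, so they coincide. Thus the integrals of $e^{-x}$ against the two measures differ by $o(1)$. Combine this with \eqref{fejer} and let $B\to\infty$.
\end{proof}

\section{Proof of the main theorem}\label{s7}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\rho_0(x)=\varphi(x)/\varphi(1)$, and for $1\le l\le p$ put
\[
\rho_l(x)=\prod_{i=1}^g\prod_\pm\frac{\cosh(x/g)-\cos(\vartheta_i\pm\theta_l)}{\cosh(1/g)-\cos(\vartheta_i\pm\theta_l)} .
\]
We have $\varphi(1)=e\Lambda(e^{-1/g})$ and $|\Lambda(e^{i\theta_l})|=e\,|\Lambda(e^{i\theta_l-1/g})|\,\rho_l(0)^{1/2}$. By the homogeneity of $\Psi$,
\begin{equation}\label{ratio}
\frac F{F_*}=e^\sigma\,\Psi\big(\rho_0(0),\rho_0''(0),\dots,\rho_0^{(2M)}(0)\big)\prod_{l=1}^p\rho_l(0)^{s_l/2}.
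\end{equation}

Each $\rho_l$ is entire, has non-negative Taylor coefficients and satisfies $\rho_l(1)=1$. So $|\rho_l|\le1$ on the unit disc. This has two consequences, both uniform in $g$, $\Theta$ and the angles. First, the arguments of the continuous function in \eqref{ratio} lie in a fixed compact set. Second, each argument is approximated arbitrarily well by a finite difference of $\rho_l$ at points of $(0,1)$.

Let $\delta>0$. By the Weierstrass theorem there is a fixed polynomial $\Pi$ in finitely many values $\rho_l(x)$, $0<x<1$, such that
\[
|F/F_*-\Pi|\le\delta
\]
everywhere.

For $0<x<1$ we have
\[
\frac{\cosh(x/g)-\cos\theta}{\cosh(1/g)-\cos\theta}=\exp\Big(-\int_{x/g}^{1/g}\mathcal P_y(\theta)\,\dd y\Big).
\]
By \eqref{poisson}, every monomial of $\Pi$ is therefore of the form $e^{-T_w}$, with $w$ a $K$-admissible function and $K$ independent of $g$ and the angles.

Fix such a monomial and a small $\varepsilon$. By Proposition \ref{harper} and \eqref{U}, for $\E=\E_q$ and for $\E=\E_H$,
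\[
\limsup\NN^{-1}\Big|\E\big[F_*e^{-T_w}\big]-e^{2\sigma x_R}\,\E\big[We^{-T_{w+v_N}}\big]\Big|\le\delta(\varepsilon).
\]
By Lemma \ref{hybrid}, $w+v_N$ is $K'$-admissible, with $K'$ depending only on $K$, $\sigma$ and $\varepsilon$. Also $x_R<2/\varepsilon$. Proposition \ref{laplace} thus gives
\[
\limsup\NN^{-1}\big|\E_q[F_*e^{-T_w}]-\E_H[F_*e^{-T_w}]\big|\le2\delta(\varepsilon).
\]
The left side does not depend on $\varepsilon$, so it vanishes. Summing over the monomials of $\Pi$ and using the first part of Proposition \ref{harper}, we obtain
\[
\limsup\NN^{-1}|\E_qF-\E_HF|\le C\delta .
\]
Since $\delta$ is arbitrary, the theorem follows.
\end{proof}

\begin{remark}
For each of the finitely many $g<n_0$, the equidistribution theorem of \cite{KaS} applies as $q\to\infty$. So the condition $g\ge n_0$ can be removed from Theorem \ref{main}, and the convergence as $q\to\infty$ is uniform over all genera.
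\end{remark}

\section{The $2j-k$ and Painlev\'e example}\label{s8}

We now combine Theorem \ref{main} with the known Haar averages. As before, $q$ and $g$ tend to infinity with no relation between them.

Let $h_0,\dots,h_M\ge0$ be real and $s=\sum_kh_k$. It is proved in \cite{AGKW} that the limit
\[
\mathfrak c(h_0,\dots,h_M):=\lim_{g\to\infty}g^{-s(s+1)/2-\sum kh_k}\;\E_H\prod_{k=0}^M\Big|\frac{\dd^k}{\dd\theta^k}\Lambda(e^{-i\theta})\Big|_{\theta=0}^{h_k}
\]
exists. It equals $c(s)$ times an explicit average over the Bessel process with parameter $s+\frac12$.

\begin{corollary}\label{joint}
For all real $h_0,\dots,h_M\ge0$,
\[
\E_q\prod_{k=0}^M\left|\frac{L^{(k)}(\frac12,\chi_D)}{(g\log q)^k}\right|^{h_k}\sim\mathfrak c(h_0,\dots,h_M)\,g^{s(s+1)/2}.
\]
In particular $\E_qL(\frac12,\chi_D)^s\sim c(s)g^{s(s+1)/2}$ for every real $s\ge0$, and \eqref{intro} holds.
\end{corollary}

\begin{proof}
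By \eqref{deriv} the product has the form \eqref{F}, with $p=0$ and $s_0=s$. The same formula shows that $\mathfrak c\ge c(s)>0$. Apply Theorem \ref{main}.
\end{proof}

For example,
\[
\E_q\sqrt{L(\tfrac12,\chi_D)}\sim2^{1/8}\,G(\tfrac32)\,\Gamma(\tfrac32)^{1/2}\,g^{3/8}.
\]

For the second derivative and an integer exponent $n$, the formula of \cite{ABP} reads, in the indexing of \eqref{tau},
\[
\mathfrak c(0,0,n)=\frac{\dd^n}{\dd u^n}\Big(e^u\,\mathcal T_{n,1}(2u)\Big)\Big|_{u=0}.
\]
This gives $\frac43$ for $n=1$ and $\frac{152}{315}$ for $n=2$. Integer exponents are also within reach of the methods of \cite{BDPW,MPPRW,Wa}. Corollary \ref{joint} shows that the interpolation of these $2j-k$ constants to real $n$ is arithmetically correct as well.

Theorem \ref{main} also applies to observables that are not moments. The weight $\Lambda(1)^s$ turns \eqref{weyl} into a Jacobi ensemble with hard edge exponent $a=s+\frac12$, and
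\[
2\varphi''(0)/\varphi(0)=g^{-2}\sum_i\sin^{-2}(\vartheta_i/2).
\]
By \cite{Gu,AGKW}, this statistic converges in law. If $\mathcal M_a(t)$ is the Laplace transform of the limit, then $\tau=t\frac{\dd}{\dd t}\log\mathcal M_a$ solves the $\sigma$-form of Painlev\'e III$'$,
\begin{equation}\label{P3}
(t\tau'')^2+4(\tau')^2(t\tau'-\tau)-(a\tau'+1)^2=0 .
\end{equation}

\begin{corollary}
Let $\xi_D(\alpha)=q^{g\alpha}L(\frac12+\alpha,\chi_D)$. For $s>0$ and $t\ge0$,
\[
\frac1{\E_q\,\xi_D(0)^s}\;\E_q\left[\xi_D(0)^s\exp\Big(-\frac{2t\,\xi_D''(0)}{(g\log q)^2\,\xi_D(0)}\Big)\right]\longrightarrow\mathcal M_{s+1/2}(t),
\]
where terms with $\xi_D(0)=0$ are read as zero.
\end{corollary}

\begin{proof}
We have $\xi_D(\alpha)=\varphi(\alpha g\log q)$. Take $\Psi(x_0,x_1)=x_0^se^{-2tx_1/x_0}$, which extends continuously by zero to $x_0=0$.
\end{proof}

So the transcendent \eqref{P3} describes the weighted distribution of second derivatives in this family of $L$-functions.

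Finally, take $\Psi=1$. Then $\E_HF$ is a Toeplitz+Hankel determinant with Fisher--Hartwig singularities. Its asymptotics are given in \cite{DIK} for separated angles, and by \cite{CGMY} it is comparable with $\NN$ uniformly in the angles. Theorem \ref{main} therefore gives the following.

\begin{corollary}
For real $s_1,\dots,s_p>0$, uniformly in $\theta_1,\dots,\theta_p$,
\[
\E_q\prod_{l=1}^p\Big|L\Big(\frac12-\frac{i\theta_l}{\log q},\chi_D\Big)\Big|^{s_l}\sim\E_H\prod_{l=1}^p|\Lambda(e^{i\theta_l})|^{s_l}.
\]
Consequently, for every real $s>0$ and every integer $p\ge1$, the averages of $\big(\int_0^{2\pi}|\Lambda(e^{i\theta})|^s\dd\theta\big)^p$ under $\E_q$ and under $\E_H$ are asymptotically equal.
\end{corollary}

\section{Prospects of future work}\label{s9}

The exact asymptotics at a fixed $q$ remain open. In Proposition \ref{transfer} the constant in $C^gq^{-c_0g}$ grows with $B$ and $m$, so a given $q$ controls only finitely many moments of bounded bandwidth. Our argument also gives no explicit rate in $q$.

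The determinants \eqref{tau} were introduced for the types $\mathrm{SO}(2N)$ and $\mathrm O^-(2N)$ as well. Bernstein--Szeg\H{o} polynomials are available for those groups. We therefore expect the method to apply to quadratic twists of an elliptic curve, given the analogue of Theorem \ref{top}.

Complex exponents would give precise large deviation asymptotics for the central value. They need a new idea, since the error in Proposition \ref{harper} is measured against the moment of the modulus. On the integrable side, it would be interesting to continue the $2j-k$ Riemann--Hilbert problem of \cite{GW2} to real $n$, and to recover $\mathfrak c(0,0,n)$ from it.

\section*{List of Symbols}
{\footnotesize
\begin{tabular}{lll}
\textbf{Symbol}&\textbf{Description}&\textbf{Definition}\\
$\E_H$, $\E_q$&Haar average and average over the family&\eqref{weyl}, \S\ref{s2}\\
$\E_G$, $\E_X$&Gaussian and Euler models&\S\ref{s2}\\
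$\varphi$&Rescaled completed characteristic polynomial&\eqref{phi}\\
$F$, $\NN$&The observable and its natural size&\eqref{F}, \eqref{N}\\
$Y_j$, $Z(u)$&Negated traces and their Gaussian generating function&\S\ref{s2}\\
$\|\cdot\|_1$, $\|\cdot\|_*$&Coefficient norm and dimension norm&\S\ref{s2}, \S\ref{s4}\\
$F_*$, $W$, $T_w$&Shifted product, polynomial weight, linear statistic&\S\ref{s5}\\
$\mathcal W_B$, $\mathcal E_{y,n}$&Test functions and Hermite components&\S\ref{s6}
\end{tabular}}

\begin{thebibliography}{99}
\footnotesize
\bibitem{ABP} S.~A.~Altu\u{g}, S.~Bettin, I.~Petrow, Rishikesh and I.~Whitehead, A recursion formula for moments of derivatives of random matrix polynomials, \emph{Q. J. Math.} 65 (2014).
\bibitem{AB} J.~C.~Andrade and C.~G.~Best, Joint moments of derivatives of characteristic polynomials of random symplectic and orthogonal matrices, \emph{J. Phys. A} 57 (2024).
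\bibitem{AK} J.~C.~Andrade and J.~P.~Keating, Conjectures for the integral moments and ratios of $L$-functions over function fields, \emph{J. Number Theory} 142 (2014).
\bibitem{ABKSW} T.~Assiotis, T.~Bothner, J.~P.~Keating, N.~Simm and F.~Wei, Painlev\'e representations for joint moments of characteristic polynomials from the orthogonal and unitary symplectic groups, arXiv:2610.29947.
\bibitem{AGKW} T.~Assiotis, M.~A.~Gunes, J.~P.~Keating and F.~Wei, Joint moments of characteristic polynomials from the orthogonal and unitary symplectic groups, arXiv:2508.09910.
\bibitem{BDPW} J.~Bergstr\"om, A.~Diaconu, D.~Petersen and C.~Westerland, Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions, arXiv:2302.07664.
\bibitem{BF} H.~M.~Bui and A.~Florea, Hybrid Euler--Hadamard product for quadratic Dirichlet $L$-functions in function fields, \emph{Proc. Lond. Math. Soc.} 117 (2018).
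\bibitem{CGMY} T.~Claeys, G.~Glesner, A.~Minakov and M.~Yang, Asymptotics for averages over classical orthogonal ensembles, \emph{Int. Math. Res. Not.} (2022).
\bibitem{CFKRS} J.~B.~Conrey, D.~W.~Farmer, J.~P.~Keating, M.~O.~Rubinstein and N.~C.~Snaith, Integral moments of $L$-functions, \emph{Proc. Lond. Math. Soc.} 91 (2005).
\bibitem{DIK} P.~Deift, A.~Its and I.~Krasovsky, Asymptotics of Toeplitz, Hankel, and Toeplitz+Hankel determinants with Fisher--Hartwig singularities, \emph{Ann. of Math.} 174 (2011).
\bibitem{DS} P.~Diaconis and M.~Shahshahani, On the eigenvalues of random matrices, \emph{J. Appl. Probab.} 31A (1994).
\bibitem{Fl} A.~Florea, The fourth moment of quadratic Dirichlet $L$-functions over function fields, \emph{Geom. Funct. Anal.} 27 (2017).
\bibitem{GW} R.~Gharakhloo and N.~S.~Witte, Modulated bi-orthogonal polynomials on the unit circle: the $2j-k$ and $j-2k$ systems, \emph{Constr. Approx.} 58 (2023).
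\bibitem{GW2} R.~Gharakhloo and N.~S.~Witte, The $2j-k$ and $j-2k$ bi-orthogonal polynomials on the unit circle: further properties and Riemann--Hilbert characterizations, arXiv:2607.00231.
\bibitem{GHK} S.~M.~Gonek, C.~P.~Hughes and J.~P.~Keating, A hybrid Euler--Hadamard product for the Riemann zeta function, \emph{Duke Math. J.} 136 (2007).
\bibitem{Gu} M.~A.~Gunes, Characteristic polynomials of orthogonal and symplectic random matrices, Jacobi ensembles \& $L$-functions, \emph{Random Matrices Theory Appl.} (2024).
\bibitem{Ha} A.~J.~Harper, Sharp conditional bounds for moments of the Riemann zeta function, arXiv:1305.4618.
\bibitem{HR} C.~P.~Hughes and Z.~Rudnick, Mock-Gaussian behaviour for linear statistics of classical compact groups, \emph{J. Phys. A} 36 (2003).
\bibitem{KaS} N.~M.~Katz and P.~Sarnak, \emph{Random Matrices, Frobenius Eigenvalues, and Monodromy}, Amer. Math. Soc., 1999.
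\bibitem{KS} J.~P.~Keating and N.~C.~Snaith, Random matrix theory and $L$-functions at $s=1/2$, \emph{Comm. Math. Phys.} 214 (2000).
\bibitem{MPPRW} J.~Miller, P.~Patzt, D.~Petersen and O.~Randal-Williams, Uniform twisted homological stability, arXiv:2402.00354.
\bibitem{RS1} M.~Radziwi\l\l\ and K.~Soundararajan, Moments and distribution of central $L$-values of quadratic twists of elliptic curves, \emph{Invent. Math.} 202 (2015).
\bibitem{RS2} M.~Radziwi\l\l\ and K.~Soundararajan, Conditional lower bounds on the distribution of central values in families of $L$-functions, \emph{Acta Arith.} 214 (2024).
\bibitem{Sa} W.~Sawin, A representation theory approach to integral moments of $L$-functions over function fields, \emph{Algebra Number Theory} 14 (2020).
\bibitem{So} K.~Soundararajan, Moments of the Riemann zeta function, \emph{Ann. of Math.} 170 (2009).
\bibitem{Sz} G.~Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., 1975.
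\bibitem{Wa} V.~Y.~Wang, Notes on zeta ratio stabilization, arXiv:2402.01214.
\end{thebibliography}

\end{document}
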